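\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\twosum}[2]{\sum_{\substack{#1\\#2}}}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\title{Very Short Kloosterman Sums Over Primes\\ for Almost All Moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

This paper is about cancellation in
$$S_q(a;x)=\twosum{p\sim x}{(p,q)=1}e\Bigl(\frac{a\overline p}{q}\Bigr),\qquad (a,q)=1,$$
when $x$ is very small compared with $q$. Here $p$ is prime, $\overline p$ is its inverse modulo $q$, and $p\sim x$ means $x\leq p<2x$. The trivial bound is $O(x/\log x)$. We ask how short the sum can be if this is to be beaten for every $a$.

Garaev \cite{garaev}, for prime $q$, and Fouvry and Shparlinski \cite{fs}, for all $q$, saved a power when $q^{\frac34+\epsilon}\leq x\leq q$. Bourgain \cite{bourgain} reached $x\geq q^{\frac12+\epsilon}$ for prime $q$, and Baker \cite{baker} extended this to many composite moduli; see \cite{korolev} for more of the history. Averaging over $q$ has given larger savings. Baker showed that
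\begin{equation}\label{bakerbound}
\sum_{q\sim Q}\max_{(a,q)=1}|S_q(a;x)|\ll_\epsilon (Q^{\frac{11}{10}}x^{\frac45}+Qx^{\frac{11}{12}})Q^\epsilon
\end{equation}
for $Q^{\frac12}\leq x\leq 2Q$, and Irving \cite{irving} that
\begin{equation}\label{irvingbound}
\sum_{q\sim Q}\max_{(a,q)=1}|S_q(a;x)|\ll_\epsilon (Q^{\frac54}x^{\frac58}+Qx^{\frac9{10}}+Q^{\frac76}x^{\frac{13}{18}})Q^\epsilon
\end{equation}
for $Q^{\frac23}\leq x\leq Q^{\frac32}$. If $a$ is fixed then shorter sums are covered by the work of Duke, Friedlander and Iwaniec \cite{dfi}. With the maximum over $a$ present, all of these results stop at the square root of the modulus.

We show that for almost all moduli the cancellation persists down to lengths smaller than any power of $q$. Throughout, for $Q\geq16$, we write
$$\Xi=\Xi(Q)=(\log Q)^{\frac23}(\log\log Q)^{\frac13}.$$

\begin{thm}\label{main}
Let $Q\geq 16$, $2\leq x_0\leq Q$ and $V\geq2$. For all but
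$$O\Bigl(Q\Bigl(\frac{\Xi}{\log x_0}+\frac{\log Q\log V}{(\log x_0)^2}\Bigr)\Bigr)$$
integers $q\sim Q$ we have
$$\max_{(a,q)=1}|S_q(a;x)|\leq \frac xV\qquad\text{for every }x\in[x_0,Q].$$
Moreover, for $2\leq x\leq Q$,
\begin{equation}\label{uniform}
\sum_{q\sim Q}\max_{(a,q)=1}|S_q(a;x)|\ll\frac{Qx}{\log x}\cdot\frac{\Xi}{\log x}.
\end{equation}
The implied constants are absolute.
\end{thm}

Thus, given $A$ and $\epsilon>0$, almost all $q$ satisfy $|S_q(a;x)|\leq x(\log q)^{-A}$ for every unit $a$ and every $x$ with
$$\exp\bigl((\log q)^{\frac23+\epsilon}\bigr)\leq x\leq q.$$
In the range $x\geq q^\epsilon$ we save $q^\delta$ outside a set of moduli of upper density $O(\delta/\epsilon^2)$. Sums of similar length over \emph{all} integers can be estimated by Karatsuba's method \cite{karatsuba}; see Bourgain and Garaev \cite{bg}. That method discards the integers with no convenient factorisation, so it gives no information about primes.

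Theorem \ref{main} rests on the following mean value estimate.

\begin{thm}\label{moment}
There is an absolute constant $C$ such that, for $Q\geq16$, $x\geq2$ and any integer $k\geq1$,
\begin{equation}\label{momentbound}
\sum_{q\leq Q}\ \sumstar_{a\bmod q}|S_q(a;x)|^{2k}\leq e^{C\Xi}(8k)^k\bigl(Q^2x^k+x^{3k-1}\bigr),
\end{equation}
where the star means $(a,q)=1$. Consequently
\begin{equation}\label{power}
\sum_{q\sim Q}\max_{(a,q)=1}|S_q(a;x)|\ll_{k,\epsilon}Q^{1+\epsilon}x\Bigl(\frac{Q}{x^k}+\frac{x^{k-1}}{Q}\Bigr)^{\frac1{2k}}.
\end{equation}
\end{thm}

The term $Q^2x^k$ in (\ref{momentbound}) corresponds to square-root cancellation. Irving's count of solutions to congruences \cite[Lemma 2.3]{irving} leads to a second term $Qx^{2k}$, which is exactly large enough to allow one value of $a$ without cancellation for each $q$. Bourgain and Garaev \cite{bg} obtain a second term $x^{3k-1}$ for a single prime modulus. We have the same term after summing over all moduli.

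If $x=Q^\theta$ with $0<\theta<1$ and $1/\theta\notin\Z$, then (\ref{power}) with $k=\lceil1/\theta\rceil$ saves a power of $Q$. In particular it applies to almost all prime moduli, and we give two consequences. The first concerns a question of Erd\H os and Graham. Shparlinski \cite{shp} proved that every residue modulo a large prime $q$ is a sum of $O_\epsilon(1)$ inverses of positive integers up to $q^\epsilon$, and Glibichuk \cite{glib} showed that $O(\epsilon^{-2})$ suffice. For almost all $q$ we can use primes, and come within about a factor $2$ of the obvious lower bound $1/\epsilon$.

\begin{thm}\label{inverses}
Let $0<\epsilon<1$ and $k=\lfloor1/\epsilon\rfloor+1$. There is a $\delta>0$ such that, for all but $O_\epsilon(Q^{1-\delta})$ primes $q\sim Q$, every residue modulo $q$ has the form $\overline p_1+\ldots+\overline p_{2k}$ with primes $p_i\leq q^\epsilon$, not necessarily distinct.
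\end{thm}

The second concerns the forms $F_s=p_1\cdots p_s(1/p_1+\ldots+1/p_s)$. The largest prime factor $P^+(F_3)$ is studied in \cite{fs}, \cite{baker} and \cite{irving}. For even $s$ the next result gives a prime factor larger than $\sqrt{F_s}$ by a power of $x$.

\begin{thm}\label{forms}
If $s\geq4$ and $\theta<\lfloor s/2\rfloor$ then, for large $x$,
$$\#\{p_1,\ldots,p_s\sim x:P^+(F_s)>x^\theta\}\gg_{s,\theta}\frac{x^s}{(\log x)^s}.$$
\end{thm}

Our proofs use neither Vaughan's identity nor the Weil bound. We regard $S_q(a;x)^k$ as a sum over the rationals $1/p_1+\ldots+1/p_k$. There are about $x^k$ of these, and their numerators and denominators lie in a box of area about $x^{2k-1}$. Their number is therefore slightly more than the square root of the area, which is enough for a sharp large sieve inequality for rationals to be useful.

Such an inequality was proved by Young \cite[Theorems 1.1 and 1.2]{young}, with the loss of an $\epsilon$-th power. His result would suffice for Theorem \ref{moment} with fixed $k$ and prime moduli. To reach lengths below $Q^\epsilon$ we need an explicit loss, so we give a new proof in Section 3. We keep Young's recursive scheme, which goes back to Heath-Brown \cite{hb}, and his use of divisor switching, taken from Conrey, Iwaniec and Soundararajan \cite{cis}. In place of the functional equation for $L$-functions we use the reciprocity of Kloosterman fractions, familiar from \cite{dfi} and \cite{irving}. The large sieve alone gives nothing when $Q$ is close to an integer power of $x$. There we use a differencing argument to remove a small prime factor from the modulus, which moves the problem away from the critical size.

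The following examples indicate what is now known for the average on the left of (\ref{power}).
\begin{enumerate}
\item When $x=Q^{\frac23}$ the bound (\ref{irvingbound}) is trivial, (\ref{bakerbound}) gives $Q^{\frac{49}{30}+\epsilon}$, and (\ref{power}) gives $Q^{\frac{19}{12}+\epsilon}$.
\item When $x=Q^{\frac2{2k-1}}$ with $k\geq3$ neither earlier bound applies, and (\ref{power}) gives $Q^{1+\epsilon}x^{1-\frac1{4k}}$.
\item When $x=Q^{\frac1k}$ with $k\geq2$, (\ref{uniform}) saves a factor $(\log Q/\log\log Q)^{\frac13}$.
\end{enumerate}
In the last case we do not save a power in the average, and we prove nothing about prime moduli. None of our results applies to a prescribed individual modulus.

\section{Lemmas}

For $v=(h,n)$ and $v'=(h',n')$ in $\Z^2$ put $v\wedge v'=hn'-h'n$. By an \emph{$X$-set} we mean a finite set $\cV$ of primitive vectors such that $0<|v\wedge v'|\leq X$ for distinct $v,v'\in\cV$. If $X<1$ such a set has at most one element. We begin with some geometry.

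\begin{lem}\label{geometry}
Let $X\geq1$ and let $\cV$ be an $X$-set.
\begin{enumerate}
\item[(i)] For $U\geq1$ we can partition $\cV$ into $O(U)$ sets, each an $(X/U)$-set.
\item[(ii)] We can partition $\cV$ into $O(\log2X)$ sets, on each of which there are real functions $s(v)\in[1,2]$ and $u(v)$ with
$$|v\wedge v'|=s(v)s(v')|u(v)-u(v')|.$$
\item[(iii)] Some element of $GL_2(\Z)$ maps $\cV$ into a box $|h|\leq H$, $|n|\leq N$ with $1\leq N\leq H$ and $NH\ll X$.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume $\#\cV\geq2$. Choose $v_1,v_2\in\cV$ with $d=|v_1\wedge v_2|$ maximal. By Cramer's rule each $v\in\cV$ equals $\sigma v_1+\tau v_2$ with $\sigma,\tau\in d^{-1}\Z\cap[-1,1]$. For (i) and (ii) it is enough, by symmetry, to treat the vectors with $|\sigma|\geq|\tau|$. For these $1/X\leq|\sigma|\leq1$ and
$$|v\wedge v'|=d\,|\sigma\sigma'|\,\Bigl|\frac\tau\sigma-\frac{\tau'}{\sigma'}\Bigr|.$$
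Dividing the range of $\tau/\sigma$ into intervals of length $1/U$ proves (i). Dividing the range of $|\sigma|$ dyadically proves (ii).

For (iii), use the Euclidean norm in which $v_1,v_2$ are orthonormal. Then $\Z^2$ has covolume $1/d$ and $|v|\leq\sqrt2$ on $\cV$. A reduced basis $b_1,b_2$ satisfies $|b_1|\leq|b_2|\leq1$, $|b_1||b_2|\geq1/d$ and $|hb_1+nb_2|\gg|h||b_1|+|n||b_2|$. In this basis we may take $H=c/|b_1|$ and $N=c/|b_2|$ for a large constant $c$.
\end{proof}

Next we introduce a substitute for the Ramanujan sum $c_q$ which is suited to primitive vectors. Let $\psi(d)=d\prod_{p|d}(1+1/p)$ and
$$\kappa_q(m)=\sum_{d|(q,m)}\mu(q/d)\psi(d).$$
This is multiplicative in $q$, with
$$\kappa_p(m)=(p+1)1_{p|m}-1,\qquad \kappa_{p^j}(m)=(1+1/p)c_{p^j}(m)\quad(j\geq2).$$
In particular $\kappa_q(0)\leq q$. By M\"obius inversion,
\begin{equation}\label{detect}
1_{d|m}=\frac1{\psi(d)}\sum_{q|d}\kappa_q(m).
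\end{equation}

We also regard $\kappa_q$ as the kernel $\kappa_q(v\wedge v')$ on pairs of primitive vectors. For two kernels, $A\preceq B$ means that $B-A$ is positive semidefinite. Put
$$K_{a/q}(h,n)=1_{(n,q)=1}\,e\Bigl(\frac{ah\overline n}{q}\Bigr)$$
and define the positive semidefinite kernels
$$C_{g,r}(v,v')=1_{g|n}1_{g|n'}\sumstar_{a\bmod r}K_{a/r}(h,n/g)\overline{K_{a/r}(h',n'/g)}.$$
Thus $C_{g,r}(v,v')=c_r((v\wedge v')/g)$ if $(n,gr)=(n',gr)=g$, and it vanishes otherwise. As usual $\omega(n)$ is the number of distinct prime factors of $n$.

\begin{lem}\label{kernels}
For every $q\geq1$ and real $\lambda\geq1$,
$$C_{1,q}\preceq\kappa_q\preceq\Bigl(\frac{\psi(q)}q\Bigr)^2\sum_{lgr=q}\frac{\mu^2(l)(1+\lambda)^{\omega(l)}}{l}\,g\Bigl(1+\frac1\lambda\Bigr)^{\omega(g)}C_{g,r}.$$
\end{lem}
\begin{proof}
Each of the three kernels is multiplicative in $q$. Entrywise products of positive semidefinite kernels are positive semidefinite, so we may assume $q=p^j$.

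Let $\xi(v)=1-(p+1)1_{p|n}$. On distinguishing whether $p$ divides neither, one or both of $n,n'$, we find that
$$\kappa_p(v\wedge v')=(1+1/p)C_{1,p}(v,v')+\xi(v)\xi(v')/p.$$
This gives the lower bound for $j=1$. The inequality $|y+z|^2\leq(1+\lambda)|y|^2+(1+1/\lambda)|z|^2$ gives the upper bound,
\begin{equation}\label{primecase}
\kappa_p\preceq\Bigl(1+\frac1p\Bigr)^2\Bigl(C_{1,p}+\Bigl(1+\frac1\lambda\Bigr)pC_{p,1}+\frac{1+\lambda}pC_{1,1}\Bigr).
\end{equation}

Now let $j\geq2$. Then $\kappa_{p^j}$ vanishes unless $p^{j-1}\mid v\wedge v'$, in which case $(n,p^{j-1})=(n',p^{j-1})=p^i$, say. So the kernel is block diagonal with respect to $i$. For $i\leq j-2$ the block is $(1+1/p)p^iC_{p^i,p^{j-i}}$. On the block $i=j-1$ put $\tilde v=(h,n/p^{j-1})$. There the kernel equals
$$(1+1/p)p^{j-1}c_p(\tilde v\wedge\tilde v')=p^{j-1}\bigl(\kappa_p(\tilde v\wedge\tilde v')-1/p\bigr).$$
Since $p\nmid hh'$, the left side is a positive multiple of $C_{1,p}$ with the coordinates of $\tilde v,\tilde v'$ interchanged, and so is positive semidefinite. This proves the lower bound. For the upper bound we drop the term $-1/p$ and apply (\ref{primecase}) to $\tilde v,\tilde v'$.
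\end{proof}

The weights $1/\psi(d)$ in (\ref{detect}) will be summed using the next lemma.

\begin{lem}\label{psisum}
There are real numbers $\rho_q$ with the following property. If $W$ is smooth and supported in $[\frac14,4]$ then, uniformly for $q\geq1$ and $z\geq1$,
$$\sum_{q|d}\frac{W(d/z)}{\psi(d)}=\rho_q\int_0^\infty W(u)\frac{du}u+O_W\Bigl(\frac{\log2z}{z}\Bigr).$$
\end{lem}
\begin{proof}
We have $d/\psi(d)=\sum_{m|d}\mu(m)/\psi(m)$. Also, for any $l\geq1$,
$$\sum_{l|d}\frac{W(d/z)}d=\frac1l\int_0^\infty W(u)\frac{du}u+O_W\Bigl(\frac1{\max(z,l)}\Bigr).$$
This follows by comparison with an integral if $l\leq4z$, and the sum is empty otherwise. Taking $l=[m,q]$ gives the result with $\rho_q=\sum_m\mu(m)/(\psi(m)[m,q])$, because $\sum_m(m\max(z,m))^{-1}\ll z^{-1}\log 2z$.
\end{proof}

The last two lemmas are standard. The first is a periodic form of Gallagher's lemma \cite{gallagher}, and the second is a crude bound for a GCD sum.

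\begin{lem}\label{gall}
For $T\geq1$, finitely many real $\alpha$ and any complex $z_\alpha$,
$$\sum_{|j|\leq2T}\Bigl|\sum_\alpha z_\alpha e(j\alpha)\Bigr|^2\ll T^2\int_0^1\Bigl|\sum_{\|\alpha-\beta\|\leq1/(8T)}z_\alpha\Bigr|^2d\beta.$$
\end{lem}
\begin{proof}
The sum inside the integral has Fourier coefficients $\frac{\sin(\pi j/4T)}{\pi j}\sum_\alpha z_\alpha e(-j\alpha)$. The first factor is $\gg1/T$ for $|j|\leq2T$, so Parseval's identity gives the result.
\end{proof}

\begin{lem}\label{gcd}
For $G,\lambda\geq1$ and $y_g\geq0$,
$$\sum_{g,g'\sim G}\frac{\sqrt{gg'}}{[g,g']}y_gy_{g'}\leq(\log3G)^{O(\lambda)}G^{\frac2\lambda}\sum_{g\sim G}y_g^2.$$
\end{lem}
\begin{proof}
Put $y_g=0$ unless $g\sim G$. Since $(g,g')\leq\sum_{d|(g,g')}d$, the left side is at most
$$\sum_d\Bigl(\sum_u\frac{y_{du}}{\sqrt u}\Bigr)^2\leq\Bigl(\sum_{u<2G}\frac{\lambda^{\omega(u)}}u\Bigr)\sum_gy_g^2\sum_{u|g}\lambda^{-\omega(u)}.$$
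The first factor is at most $\prod_{p<2G}(1+\lambda/(p-1))\leq(\log3G)^{O(\lambda)}$. The innermost sum is $\prod_{p^j\|g}(1+j/\lambda)\leq g^{2/\lambda}$.
\end{proof}

\section{Estimates for Bilinear Forms}

For a finitely supported function $f$ on primitive vectors, let $\|f\|^2=\sum|f(v)|^2$ and
$$E_q(f)=\sum_{v,v'}f(v)\overline{f(v')}\kappa_q(v\wedge v').$$
By Lemma \ref{kernels} this form is positive semidefinite, and
\begin{equation}\label{bessel}
\sumstar_{a\bmod q}\Bigl|\sum_vf(v)K_{a/q}(v)\Bigr|^2\leq E_q(f).
\end{equation}
The advantage of $E_q$ is that it is unchanged by the action of $GL_2(\Z)$, and by replacing any $v$ with $-v$.

Let $\Delta(Q,X)$ be the least number such that
$$\sum_{q\leq Q}E_q(f)\leq\Delta(Q,X)\|f\|^2$$
whenever $f$ is supported on an $X$-set. It is nondecreasing in both variables, and $\Delta(Q,X)\leq Q^2$ for $X<1$. Lemma \ref{geometry}(i) and Cauchy's inequality give
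\begin{equation}\label{cover}
\Delta(Q,UX)\ll U\Delta(Q,X)\qquad(U\geq1).
\end{equation}
Our aim is to show that $\Delta(Q,X)$ is not much larger than $Q^2+X$. First we use divisor switching to replace large moduli by smaller ones.

\begin{lem}\label{switch}
If $N\geq1$ and $0<X\leq N^2$ then
$$\Delta(N,X)\ll(\log2N)^4N^2\Bigl(1+\sup_{1\leq R\leq2X/N}\frac{\Delta(R,RN)}{RN}\Bigr),$$
an empty supremum being $0$.
\end{lem}
\begin{proof}
We may assume $X\geq1$. Write $L=\log2N$. At the cost of a factor $O(L)$ we may suppose that $f$ is supported on one of the sets in Lemma \ref{geometry}(ii). The moduli $q\leq X/N$ contribute at most $\Delta(X/N,X)\|f\|^2$, which is acceptable since $X\leq N^2$.

Fix a smooth $w\geq0$, supported in $[1,4]$, with $w\geq1$ on $[2,3]$. Put
$$A_q=\sum_{q|d}\frac{w(d/N)}{\psi(d)},\qquad B_q(t)=\sum_{q|d}\frac{w(|t|/dN)}{\psi(d)}.$$
Note that $B_q(t)=0$ for $|t|\leq qN$. For an integer $m\neq0$ we have
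$$\sum_{d|m}w(d/N)=\sum_{d|m}w(|m|/dN).$$
Expanding both sides by (\ref{detect}), we obtain, for all $|m|\leq X$,
\begin{equation}\label{delta}
\sum_{q>X/N}A_q\kappa_q(m)=1_{m=0}\sum_dw(d/N)+\sum_{q\leq X/N}(B_q(m)-A_q)\kappa_q(m).
\end{equation}
We set $m=v\wedge v'$, multiply by $f(v)\overline{f(v')}$ and sum. Each $q\leq N$ has a multiple in $[2N,3N]$, so $A_q\gg1/(NL)$ for such $q$. By positivity the left side of (\ref{delta}) gives
\begin{equation}\label{leftside}
\gg\frac1{NL}\sum_{X/N<q\leq N}E_q(f).
\end{equation}
Since $v\wedge v'=0$ only when $v=v'$, the first term on the right gives $O(N\|f\|^2)$.

It remains to treat the last sum in (\ref{delta}), for which we may assume $X\geq N$. We apply Lemma \ref{psisum} to $A_q$ with $z=N$ and $W=w$, and to $t^jB_q^{(j)}(t)$ with $z=|t|/N$ and $W(u)=u^{-j}w^{(j)}(1/u)$. The main terms of $A_q$ and $B_q(t)$ are equal. The main term vanishes for $j\geq1$, as $\int y^{j-1}w^{(j)}(y)\,dy=0$. Hence
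$$\frac{d^j}{dt^j}(B_q(t)-A_q)\ll_j\frac{LN}{|t|^{j+1}}\qquad(qN\leq|t|\leq4X,\ j\geq0),$$
where we have used $|t|\leq4N^2$. For $|t|\leq qN$ the function is the constant $-A_q\ll1/q$.

Let $Y$ run over the numbers $2^iN<2X$ with $i\geq0$, and let $Y_q$ be the least of them with $Y_q\geq qN$. Fix a smooth even $\chi$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. For $|t|\leq X$ we have
$$1=\chi(t/Y_q)+\sum_{Y>Y_q}\bigl(\chi(t/Y)-\chi(2t/Y)\bigr).$$
Accordingly $B_q(t)-A_q=\sum_{Y\geq qN}F_{q,Y}(t)$ in this range, where $F_{q,Y}$ is even, is supported in $[-2Y,2Y]$, and satisfies $F_{q,Y}^{(j)}\ll_jLNY^{-j-1}$. We claim that for each $Y$,
\begin{equation}\label{local}
\sum_{q\leq Y/N}\Bigl|\sum_{v,v'}f(v)\overline{f(v')}\kappa_q(v\wedge v')F_{q,Y}(v\wedge v')\Bigr|\ll\frac{LN}Y\Delta(Y/N,Y)\|f\|^2.
\end{equation}

To see this let $f_i$ be the restriction of $f$ to $iY\leq u(v)<(i+1)Y$. It is supported on a $4Y$-set. Only pairs $f_i,f_{i'}$ with $|i-i'|\leq3$ contribute. For such a pair
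$$F_{q,Y}(v\wedge v')=F_{q,Y}\bigl(Yss'(z-z')\bigr),$$
where $s=s(v)$, $s'=s(v')$, $z=u(v)/Y-i$ and $z'=u(v')/Y-i$ all lie in a fixed bounded interval. Multiply this function of four variables by a fixed smooth cutoff equal to $1$ on the relevant range. Its Fourier transform is then $O(LNY^{-1}(1+|\zeta|)^{-5})$ for $\zeta\in\mathbb R^4$, uniformly in $q$. Fourier inversion separates $v$ from $v'$, replacing $f_i,f_{i'}$ by functions $\tilde f_i,\tilde f_{i'}$ which have the same absolute values and do not depend on $q$. By Cauchy's inequality and (\ref{cover}), the resulting sum is at most
$$\sum_{q\leq Y/N}E_q(\tilde f_i)^{\frac12}E_q(\tilde f_{i'})^{\frac12}\ll\Delta(Y/N,Y)\|f_i\|\|f_{i'}\|.$$
Integrating over $\zeta$ and summing over $i,i'$ proves (\ref{local}).

There are $O(L)$ values of $Y$. On writing $R=Y/N$ and comparing with (\ref{leftside}) we obtain the lemma.
\end{proof}

We now fix a parameter $M>1$ and define the nondecreasing function
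$$D(Q)=1+\sup\Bigl\{\frac{\Delta(R,X)}X:1\leq R\leq Q,\ X\geq MR^2\Bigr\},$$
with $D(Q)=1$ for $Q<1$. Lemma \ref{switch} implies that
\begin{equation}\label{switchD}
\Delta(N,X)\ll(\log2N)^4N^2D(2X/N)\qquad\text{if }N\geq1,\ N^2\geq2MX.
\end{equation}
Next we use reciprocity to interchange the moduli with the denominators.

\begin{lem}\label{recip}
Let $Q\geq1$, $1\leq N\leq H$ and $NH\geq MQ^2$. Let
$$\Phi(h,n)=\sum_{q\leq Q}\ \sumstar_{1\leq a\leq q}\gamma(a/q)K_{a/q}(h,n)$$
with arbitrary complex coefficients $\gamma$. Then
$$\sum_{1\leq n\leq N}\twosum{|h|\leq H}{(h,n)=1}|\Phi(h,n)|^2\ll(\log2N)^5NH\,D(Q/\sqrt M)\,\|\gamma\|^2.$$
\end{lem}
\begin{proof}
Write $\alpha=a/q$. We may assume that $\gamma$ is supported in $(0,\frac12]$ or in $(\frac12,1]$. Consider a range $N_1/2<n\leq N_1$ with $1\leq N_1\leq N$, and put $T=2H/N_1$. Write $h=jn+b$ with $0\leq b<n$, so that $(b,n)=1$ and $|j|\leq2T$. The identity
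$$\frac{\overline n}q+\frac{\overline q}n\equiv\frac1{nq}\pmod1$$
shows that
$$K_{a/q}(h,n)=K_{-b/n}(a,q)\,e(j\alpha)\,e(\alpha b/n).$$
Both $\alpha$ and $b/n$ lie in $[0,1]$. We may therefore delete the last factor at the cost of a constant, by expanding it as a power series and using Minkowski's inequality.

Now apply Lemma \ref{gall} to the sum over $j$. For each $\beta$, the vectors $(a,q)$ with $\gamma(a/q)\neq0$ and $\|a/q-\beta\|\leq1/(8T)$ form an $X_1$-set, where
$$X_1=\frac{Q^2}{4T}=\frac{Q^2N_1}{8H}.$$
We sum over $b$ and $n$ using (\ref{bessel}), with $n$ as the modulus, and then integrate over $\beta$. Our range of $n$ thus contributes
$$\ll T\Delta(N_1,X_1)\|\gamma\|^2.$$
Put $N_2=\sqrt{NN_1}\geq N_1$. Then $N_2^2\geq2MX_1$. Since $H^2\geq MQ^2$ we also have $2X_1/N_2\leq Q^2/H\leq Q/\sqrt M$. So (\ref{switchD}) gives
$$T\Delta(N_1,X_1)\leq T\Delta(N_2,X_1)\ll(\log2N)^4NH\,D(Q/\sqrt M).$$
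Summing over $O(\log 2N)$ values of $N_1$ completes the proof.
\end{proof}

Together with the upper bound in Lemma \ref{kernels} this gives a recursion for $D$.

\begin{lem}\label{recursion}
Let $Q_0\geq16$, $\cL=\log Q_0$, $1<M\leq Q_0$ and $\lambda\geq1$. For $1\leq Q\leq Q_0$ we have
$$D(Q)\leq\cL^{O(\lambda)}\sup_{1\leq G\leq Q}G^{\frac4\lambda}D\Bigl(\frac Q{G\sqrt M}\Bigr).$$
\end{lem}
\begin{proof}
The right side is nondecreasing in $Q$. By (\ref{cover}) it is therefore enough to show that it bounds $\Delta(Q,X)/X$ for $X=MQ^2$.

Let $f$ be supported on an $X$-set $\cV$. By Lemma \ref{geometry}(iii) we may assume that $|h|\leq H$ and $|n|\leq N$ on $\cV$, where $1\leq N\leq H$. Increasing $H$ if necessary, we have $4X\leq NH\ll X$. At most one vector has $n=0$, and it may be removed at the cost of a factor $2$ and a term $O(Q^2\|f\|^2)$. After changing signs we have $n\geq1$ on $\cV$.

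We apply Lemma \ref{kernels}. The factor $(\psi(q)/q)^2$ and the sum over $l$ contribute $\cL^{O(\lambda)}$, and $(1+1/\lambda)^{\omega(g)}\leq g^{2/\lambda}$. Splitting $g$ dyadically, we get
$$\sum_{q\leq Q}E_q(f)\leq\cL^{O(\lambda)}G^{\frac2\lambda}\sum_{g\sim G}g\sum_{r\leq Q/G}\ \sumstar_{a\bmod r}\Bigl|\twosum{(h,n)\in\cV}{g|n}f(h,n)K_{a/r}(h,n/g)\Bigr|^2$$
for some $1\leq G\leq Q$. By duality it suffices to prove that
\begin{equation}\label{dual}
\sum_{(h,n)\in\cV}\Bigl|\twosum{g\sim G}{g|n}\sqrt g\,\Phi_g(h,n/g)\Bigr|^2\leq\cL^{O(\lambda)}G^{\frac2\lambda}XD\Bigl(\frac Q{G\sqrt M}\Bigr)\sum_{g\sim G}\|\gamma_g\|^2,
\end{equation}
where $\Phi_g$ is as in Lemma \ref{recip}, with moduli $r\leq Q/G$ and arbitrary coefficients $\gamma_g$.

Expand the square. A pair $g,g'$ involves only those $n$ which are divisible by $m=[g,g']$. Write $n=mn_1$ and $u=m/g$. Then
$$K_{a/r}(h,n/g)=1_{(u,r)=1}K_{a\overline u/r}(h,n_1).$$
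So $\Phi_g(h,n/g)$, as a function of $(h,n_1)$, again has the form in Lemma \ref{recip}, with coefficients of norm at most $\|\gamma_g\|$. We may assume $m\leq N$, since otherwise there are no such $n$. As $m\leq4G^2$ we have $(N/m)H\geq M(Q/G)^2$, and the lemma yields
$$\twosum{(h,n)\in\cV}{m|n}|\Phi_g(h,n/g)|^2\ll\cL^5\frac XmD\Bigl(\frac Q{G\sqrt M}\Bigr)\|\gamma_g\|^2.$$
The same holds for $g'$. By Cauchy's inequality the left side of (\ref{dual}) is
$$\ll\cL^5XD\Bigl(\frac Q{G\sqrt M}\Bigr)\sum_{g,g'\sim G}\frac{\sqrt{gg'}}{[g,g']}\|\gamma_g\|\|\gamma_{g'}\|,$$
and (\ref{dual}) follows from Lemma \ref{gcd}.
\end{proof}

Iterating, we arrive at our explicit form of Young's inequality.

\begin{lem}\label{sieve}
If $Q\geq16$ and $f$ is supported on an $X$-set then
$$\sum_{q\leq Q}\ \sumstar_{a\bmod q}\Bigl|\twosum{(h,n)}{(n,q)=1}f(h,n)e\Bigl(\frac{ah\overline n}q\Bigr)\Bigr|^2\leq e^{O(\Xi)}(Q^2+X)\|f\|^2.$$
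\end{lem}
\begin{proof}
Take $Q_0=Q$, $\lambda=(\cL/\log\cL)^{\frac13}$ and $M=Q^{1/\lambda}=e^\Xi$. Apply Lemma \ref{recursion} repeatedly until the argument of $D$ is less than $1$. This takes at most $2\lambda+1$ steps, and the product of the values of $G$ which occur is at most $Q$. Therefore
$$D(Q)\leq\cL^{O(\lambda^2)}Q^{\frac4\lambda}=e^{O(\Xi)}.$$
Since $\Delta(Q,X)\leq D(Q)\max(X,MQ^2)$, the result follows from (\ref{bessel}).
\end{proof}

\section{Proof of the Theorems}

Let $P$ be the number of primes $p\sim x$, so that $P\leq x$ and $P\asymp x/\log x$. We start with Theorem \ref{moment}, on which the others depend.

\subsection{Proof of Theorem \ref{moment}}

If $k\geq x$ then (\ref{momentbound}) follows from the trivial bound $Q^2x^{2k}$. Suppose that $k<x$. For coprime $h,n\geq1$ let $f(h,n)$ be the number of solutions of
$$\frac1{p_1}+\ldots+\frac1{p_k}=\frac hn,\qquad p_i\sim x.$$
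Each prime $p\sim x$ occurs among the $p_i$ with some multiplicity $m_p\leq k<p$. It follows that $n$ is the product of the distinct $p_i$, and that $h/n$ determines each $m_p$ modulo $p$, hence exactly. Thus $f\leq k!$ and $\|f\|^2\leq k!\,x^k$. Moreover $(n,q)=1$ precisely when no $p_i$ divides $q$, so
$$S_q(a;x)^k=\sum_{(h,n)}f(h,n)K_{a/q}(h,n).$$
Any two vectors in the support of $f$ satisfy
$$|hn'-h'n|=nn'\Bigl|\frac hn-\frac{h'}{n'}\Bigr|\leq(2x)^{2k}\frac kx.$$
Lemma \ref{sieve} with $X=k4^kx^{2k-1}$ now gives (\ref{momentbound}), since $k4^kk!\leq(8k)^k$. We deduce (\ref{power}) from H\"older's inequality and (\ref{momentbound}) with $2Q$ in place of $Q$.

\subsection{Proof of Theorem \ref{main}}

Put $\cL=\log Q$, $k_0=\cL/\log x_0$,
$$\eta=\frac\Xi{\log x_0}+\frac{\cL\log V}{(\log x_0)^2}\qquad\text{and}\qquad W=x_0^\eta=e^\Xi V^{k_0}.$$
We must show that there are $O(\eta Q)$ exceptional moduli, so we may assume that $\eta$ is less than a small absolute constant. Then $Q$ is large, $\log x_0\geq\Xi$ and $V\leq x_0^\eta$. We also have $\eta\geq1/\cL$, and $k_0\log\cL\leq\Xi$ because $\cL\log\cL\leq\Xi^2$.

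Suppose that $x\geq2$, $16\leq Z\leq4Q^2$ and $1\leq k\leq4k_0$. Theorem \ref{moment} shows that
\begin{equation}\label{large}
\#\Bigl\{d\leq Z:\max_{(c,d)=1}|S_d(c;x)|\geq\frac x{16V^2}\Bigr\}\leq W^{O(1)}\Bigl(\frac{Z^2}{x^k}+x^{k-1}\Bigr).
\end{equation}

Let $R=W^A$, where $A$ is a large absolute constant. The exponents $O(1)$ below do not depend on $A$. As $\eta$ is small we may assume $R\leq x_0^{1/6}$. Call $q\sim Q$ \emph{typical} if it has at most $\cL^2$ divisors and there is a prime $r\in[R,x_0^{1/6}]$ with $r|q$ and $r^2\nmid q$. By the upper bound sieve \cite[Theorem 2.2]{hr}, the number of $q\sim Q$ with no prime factor in this interval is $O(Q\log R/\log x_0)$. The number of $q\sim Q$ which are not typical is therefore
$$\ll\frac Q\cL+\frac QR+Q\frac{\log R}{\log x_0}\ll\eta Q.$$

Call $q$ \emph{bad at $x$} if $\max_{(a,q)=1}|S_q(a;x)|\geq x/(2V)$. We have $|S_q(a;x)-S_q(a;x')|\leq3|x-x'|+2$, and $x_0/V$ is large. Hence every exceptional modulus is bad at one of the $O(V\cL)$ points $x_0(1+\frac1{10V})^i$ in $[x_0,Q]$. We will prove that, for each $x\in[x_0,Q]$,
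\begin{equation}\label{goal}
\#\{q\sim Q:q\text{ is typical and bad at }x\}\leq W^{O(1)}QR^{-\frac14}.
\end{equation}
For sufficiently large $A$ the total over all these points is $O(Q/W)=O(\eta Q)$, as required.

Let $k$ be the least integer with $x^k\geq QR^{-\frac14}$. Then $1\leq k\leq2k_0$ and $x^{k-1}<QR^{-\frac14}$. If $x^k\geq QR^{\frac14}$ then (\ref{goal}) follows from (\ref{large}) with $Z=2Q$. We may therefore assume that
\begin{equation}\label{critical}
QR^{-\frac14}\leq x^k\leq QR^{\frac14}.
\end{equation}

Fix a prime $r\in[R,x_0^{1/6}]$ and put $N=Q/r$. Let $\mathcal B$ be the set of $s\sim N$ such that $r\nmid s$ and $rs$ is typical and bad at $x$. For each $s\in\mathcal B$ choose a unit $a$ with $|S_{rs}(a;x)|\geq x/(2V)$, and write
$$\frac a{rs}\equiv\frac{b_s}r+\frac{c_s}s\pmod1,\qquad 0\leq b_s<r,\quad(c_s,s)=1.$$
Put $z_s(p)=K_{c_s/s}(1,p)$. Since $r<x$ we have
$$S_{rs}(a;x)=\sum_{p\sim x}e\Bigl(\frac{b_s\overline p}r\Bigr)z_s(p).$$
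Suppose that exactly $n_b$ elements of $\mathcal B$ have $b_s=b$. We add their sums with suitable factors of modulus $1$ and apply Cauchy's inequality in $p$. This removes the factor depending on $r$ and leaves
$$\frac{n_b^2x}{4V^2}\leq\sum_{b_s=b_{s'}=b}\Bigl|\sum_{p\sim x}z_s(p)\overline{z_{s'}(p)}\Bigr|.$$
Each inner sum is at most $x$, so at least $n_b^2/(8V^2)$ of the pairs satisfy
\begin{equation}\label{pair}
\Bigl|\sum_{p\sim x}z_s(p)\overline{z_{s'}(p)}\Bigr|\geq\frac x{8V^2}.
\end{equation}
Let $J$ be the number of all pairs $(s,s')\in\mathcal B^2$ satisfying (\ref{pair}). Summing over $b$ gives
\begin{equation}\label{Jlower}
J\geq\frac{(\#\mathcal B)^2}{8V^2r}.
\end{equation}

We bound $J$ from above according to the value of $u=(s,s')$. There are $O(N^2/r^2)$ pairs with $u>r^2$. Suppose that $u\leq r^2$, and write $s=us_1$, $s'=us_2$ and
$$\frac{c_s}s-\frac{c_{s'}}{s'}=\frac cd$$
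in lowest terms. Then $d\mid us_1s_2$, so $d\leq4N^2/u$ and $d$ has at most $\cL^4$ divisors. Any prime factor of $s_1$ divides $s$ to a higher power than it divides $s'$, and similarly for $s_2$. Hence $s_1s_2\mid d$, and at most $\cL^8$ pairs correspond to given $u$ and $d$.

We have $z_s(p)\overline{z_{s'}(p)}=e(c\overline p/d)$ except for the $O(\cL)$ primes dividing $ss'$. Thus (\ref{pair}) implies $|S_d(c;x)|\geq x/(16V^2)$. We count the possible $d$ by (\ref{large}), with $Z=4N^2/u$ and with $2k$ in place of $k$. Summing over $u$ gives
$$J\leq W^{O(1)}\Bigl(\frac{N^4}{x^{2k}}+r^2x^{2k-1}+\frac{N^2}{r^2}\Bigr).$$
Combining this with (\ref{Jlower}), and then using (\ref{critical}) and $R\leq r\leq x^{1/6}$, we find that
$$\Bigl(\frac{\#\mathcal B}N\Bigr)^2\leq W^{O(1)}\Bigl(\frac{Q^2}{rx^{2k}}+\frac{r^5x^{2k-1}}{Q^2}+\frac1r\Bigr)\leq W^{O(1)}r^{-\frac12}.$$
Therefore $\#\mathcal B\leq W^{O(1)}Qr^{-\frac54}$. Summing over $r\geq R$ proves (\ref{goal}), and with it the first part of the theorem.

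The bound (\ref{uniform}) is trivial if $\log x\leq\Xi$. Otherwise take $x_0=x$ and $V=\cL^2$, so that $\eta\ll\Xi/\log x$. The exceptional moduli contribute $O(\eta Qx/\log x)$ and the rest contribute $O(Qx/\cL^2)$, which proves (\ref{uniform}).

\subsection{Proof of Theorem \ref{inverses}}

For a prime $q\geq2x$ let $J_s(q,b)$ be the number of solutions of
$$\overline p_1+\ldots+\overline p_s\equiv b\pmod q,\qquad p_i\sim x.$$
If $s\geq2k$ then, by orthogonality,
$$\max_b\Bigl|J_s(q,b)-\frac{P^s}q\Bigr|\leq\frac{x^{s-2k}}q\sumstar_{a\bmod q}|S_q(a;x)|^{2k}.$$
Fix $k\geq2$ and $k-1<\theta_1\leq\theta_2<k$. By Theorem \ref{moment} there is a $\delta_1>0$ such that, for large $x$ and $x^{\theta_1}\leq Q\leq x^{\theta_2}$,
\begin{equation}\label{level}
\twosum{q\sim Q}{q\text{ prime}}\max_b\Bigl|J_s(q,b)-\frac{P^s}q\Bigr|\ll P^sx^{-\delta_1}.
\end{equation}

With $k$ as in the theorem we have $1\leq k-1\leq1/\epsilon<k$. Choose $\theta_1=\theta_2\in(1/\epsilon,k)$, $s=2k$ and $x=Q^{1/\theta_1}$. Then $2x\leq Q^\epsilon$ for large $Q$. A prime $q$ for which some residue is not represented contributes at least $P^s/(2Q)$ to (\ref{level}). There are therefore $O(Qx^{-\delta_1})$ such primes.

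\subsection{Proof of Theorem \ref{forms}}

Let $k=\lfloor s/2\rfloor\geq2$ and choose $\max(\theta,k-1)<\theta_1<\theta_2<k$. A prime $q\geq2x$ divides $F_s$ exactly when $\overline p_1+\ldots+\overline p_s\equiv0\pmod q$. Applying (\ref{level}) in dyadic ranges, together with Mertens' theorem, we get
$$\sum_{p_1,\ldots,p_s\sim x}\#\{q\text{ prime}:x^{\theta_1}\leq q\leq x^{\theta_2},\ q|F_s\}=\Bigl(\log\frac{\theta_2}{\theta_1}+o(1)\Bigr)P^s.$$
Since $0<F_s\ll_sx^{s-1}$ and $\theta_1>1$, each summand is at most $s$ for large $x$. So $\gg_{s,\theta}P^s$ of the summands are nonzero, and for each of these $P^+(F_s)>x^\theta$.

\end{document}
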